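\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\HH{{\mathcal{H}}}
\newcommand\eps{\varepsilon}
\newcommand\id{{\operatorname{id}}}
\newcommand\Aut{\operatorname{Aut}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}

\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title{A linear algebra proof of the finitary Gromov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the Shalom--Tao theorem, with an improved threshold. If $d \geq 1$, and a ball of \emph{some} radius $R_0 \geq \exp(\exp(40d))$ in a Cayley graph of $G$ has at most $R_0^d$ elements, then $G$ has a nilpotent subgroup of step at most $e^{35d}$ and index at most $\exp(2d^2\log^2 R_0)$. The proof rests on the singular values of a product of averaging operators. It needs no harmonic functions, no induction on $d$, and no Milnor--Wolf theorem.
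\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{gromov} proved that a finitely generated group of polynomial growth has a nilpotent subgroup of finite index. Van den Dries and Wilkie \cite{vdw} showed that a polynomial bound along an unbounded sequence of radii is enough, and Kleiner \cite{kleiner} found a proof based on harmonic functions. By making each stage of Kleiner's argument quantitative, Shalom and Tao \cite{st} showed that a single radius suffices, provided that it exceeds an explicit function of the growth exponent. In this paper we derive their theorem by a direct argument from finite-dimensional linear algebra and the pigeonhole principle. We first recall their terminology.

\begin{definition}[Growth at one scale]
We write $(G,S)$ for a group $G$ together with a finite, non-empty, symmetric generating set $S$. The set of products of at most $r$ elements of $S$ is denoted $B_S(r)$. We call $(G,S)$ an \emph{$(R_0,d)$-growth group} if $|B_S(R_0)| \leq R_0^d$.
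\end{definition}

\begin{definition}[Quantitative virtual nilpotency]\label{vn-def}
The pair $(G,S)$ is \emph{$(K,R,s,D)$-virtually nilpotent} if $G$ has a subgroup $(L,S_L)$, nilpotent of step at most $s$, such that $|S_L| \leq D$ and
\begin{equation}\label{qfi}
S_L \subset B_S(R), \qquad B_S(K+1) \subset B_S(K) \cdot B_{S_L}(K).
\end{equation}
\end{definition}

Iterating the last inclusion gives $G = B_S(K) \cdot L$, so it is a quantitative way of saying that $L$ has finite index.

\begin{theorem}[Finitary Gromov theorem]\label{main}
Let $(G,S)$ be an $(R_0,d)$-growth group.
\begin{itemize}
\item[(a)] If $0<d<1$ and $R_0>1$, then $(G,S)$ is $(R_0,R_0,1,1)$-virtually nilpotent.
\item[(b)] If $d \geq 1$ and
\begin{equation}\label{threshold}
R_0 \geq \exp(\exp(40d)),
\end{equation}
then $(G,S)$ is $(K,K,e^{35d},5d)$-virtually nilpotent, where $K = K(R_0,d)$ depends on $R_0$ and $d$ alone.
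\end{itemize}
\end{theorem}

The main theorem of Shalom and Tao \cite[Theorem 1.8]{st} states that, for a large absolute constant $C$, every $(R_0,d)$-growth group with $d>0$ and $R_0 \geq \exp(\exp(Cd^C))$ is $(K,K,C^d,C^d)$-virtually nilpotent for some $K = K(R_0,d)$. Theorem \ref{main} implies this for every $C \geq e^{35}$. We have not tried to optimize the numerical constants.

As in \cite{st}, we give no formula for $K(R_0,d)$. If one asks only for the step and the index, however, everything is explicit.

\begin{theorem}[Explicit index]\label{explicit}
Under the hypotheses of Theorem \ref{main}(b), $G$ has a nilpotent subgroup of step at most $e^{35d}$ and index at most $\exp(2d^2 \log^2 R_0)$. It also has a normal such subgroup of index at most $e^{R_0}$.
\end{theorem}

In \cite[Theorem 1.9]{st} an explicit index is obtained for a polycyclic subgroup. Taking $d = \frac{1}{40}\log\log R$ in Theorem \ref{main} gives the following, which appears in \cite[Corollary 1.10]{st} with the exponent $c(\log\log R)^c$ for a small $c>0$.

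\begin{corollary}[A gap above polynomial growth]
If $|B_S(R)| \leq R^{\frac{1}{40}\log\log R}$ for some $R \geq \exp(\exp(40))$, then $G$ is virtually nilpotent.
\end{corollary}

\subsection{Overview of proof}

Let $\phi$ be the convolution of the uniform probability measures on the balls of all dyadic radii between roughly $R_0^{1/2}$ and $R_0^{3/4}$. The argument has four steps.

\begin{itemize}
\item[(i)] Averaging over a ball, applied to functions on that same ball, has Hilbert--Schmidt norm exactly $1$. Convolution with $\phi$ composes about $\frac14\log_2 R_0$ such maps. It is therefore within $R_0^{-2d}$ of an operator of rank $e^{O(d)}$ (Section \ref{step1}).
\item[(ii)] After convolution with $\phi$, each short left translation is thus described by a matrix of bounded size and norm. Pigeonholing these matrices yields a finite index subgroup $G'$ whose generators are described by operators close to the identity (Section \ref{step2}).
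\item[(iii)] Commutators of operators close to the identity are much closer to it. So the $e^{O(d)}$-fold commutators of the generators of $G'$, and their conjugates by short elements, barely move $\phi$ (Section \ref{step3}).
\item[(iv)] Since $\phi$ lives on at most $R_0^d$ points, elements that move it so little generate a finite group. Hence $G'$ is nilpotent modulo a finite normal subgroup (Section \ref{step4}).
\end{itemize}

Steps (i)--(iii) are valid in every finitely generated group; the growth hypothesis enters in (iv). The routine passage from (iv) to the exact form of Theorem \ref{main} is carried out beforehand, in Sections \ref{finite-sec} and \ref{reduct-sec}.

\subsection{Comparison with other work}

The closest earlier work is \cite{st}, which contains the only previous proof that we know of with an explicit threshold for all $d$. Steps (ii) and (iii) are adapted from the box principle and the commutator bound in \cite[Section 9]{st}, including the idea of tracking a relative and an absolute error separately. The shrinking of commutators is itself classical, from the theorems of Jordan and Zassenhaus.

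The difference lies in what these two steps are applied to. In \cite{st} they act on almost harmonic functions. One must construct such functions, prove Poincar\'e and reverse Poincar\'e inequalities, establish a quantitative Kleiner theorem, select good scales and bases, and bound the oscillation of the functions from below. The outcome is a subgroup of smaller growth exponent. An induction on $d$ and a single-scale version of the theorem of Milnor \cite{milnor} and Wolf \cite{wolf}, with a lower bound for Mahler measures, are then needed to finish. Here Lemma \ref{rank} takes the place of the harmonic analysis. Moreover, nearly fixing $\phi$ already forces finiteness, so we reach a nilpotent group in one pass.

Lemma \ref{rank} has several antecedents. Multiplying volume estimates across many scales is the method of Colding and Minicozzi \cite{cm} and of Kleiner \cite{kleiner}, and controlling a determinant by a trace at each scale is in the spirit of Li \cite{li}. The inequality we use for singular values is due to Horn \cite{horn}. The Hilbert--Schmidt property of convolution underlies the Peter--Weyl theorem, and iterated averaging over intervals is a standard way to build smooth bump functions on $\R$ \cite[Section 1.3]{hormander}.

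Ozawa \cite{ozawa} gave a short functional analytic proof of Gromov's theorem. It is qualitative, and it retains the induction on the growth exponent. The theory of approximate groups of Hrushovski \cite{hrushovski} and of Breuillard, Green and Tao \cite{bgt} also leads to single-scale results. In particular, \cite[Section 11]{bgt} reaches a finite-by-nilpotent conclusion like Proposition \ref{key} below, with the stronger index bound $O_d(1)$, but with no effective threshold for $R_0$. None of these results is used in our proof.

\section{Notation}

Logarithms are natural unless a base is shown. We write $|g|$ for the word length of $g$ with respect to $S$, and abbreviate $B_S(r)$ to $B(r)$. Functions are real valued, $\|\cdot\|_2$ is the $\ell^2(G)$ norm, and $\|\cdot\|$ is the operator norm. Left translation and convolution are given by
$$ \lambda_g f(x) := f(g^{-1}x), \qquad f * \mu := \sum_{y \in G} f(y)\, \lambda_y \mu. $$
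Thus $\lambda_g(f*\mu) = (\lambda_g f)*\mu$. If $\mu$ is a probability measure, then $f*\mu$ is an average of right translates of $f$, so $\|f*\mu\|_2 \leq \|f\|_2$.

We put $[g,h] := ghg^{-1}h^{-1}$. The lower central series of a group $\Gamma$ is $\Gamma_1 := \Gamma$, $\Gamma_{j+1} := [\Gamma_j,\Gamma]$, and $\Gamma$ has step at most $s$ if $\Gamma_{s+1}$ is trivial. For $X \subset \Gamma$, let
$$ X^{[1]} := X, \qquad X^{[j+1]} := \{ [c,x] : c \in X^{[j]},\ x \in X \}. $$
If $X$ generates $\Gamma$, then $\Gamma_j$ is the normal closure of $X^{[j]}$. (This follows by induction: modulo the normal closure of $X^{[j+1]}$, the elements of $X^{[j]}$ are central.) In particular, $X^{[j]}$ generates the central factor $\Gamma_j/\Gamma_{j+1}$.

We use the following familiar observation three times.

\begin{lemma}[Small orbits are complete]\label{orbit}
Let $(G,S)$ act transitively on a set $\Omega$, and let $\omega \in \Omega$. If $|B_S(r)\omega| \leq r$ for some $r>0$, then $B_S(r)\omega = \Omega$.
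\end{lemma}

\begin{proof}
The non-empty nested sets $B_S(j)\omega$, $0 \leq j \leq \lfloor r \rfloor$, cannot increase strictly at every stage. When two consecutive ones agree, that set is invariant under $S$, and hence equals $\Omega$.
\end{proof}

\section{A finiteness reduction}\label{finite-sec}

In Theorem \ref{main}(a) we have $|B(R_0)| < R_0$. So $G = B(R_0)$ by Lemma \ref{orbit}, and we may take $L = S_L = \{\id\}$. For part (b), it is enough to prove a statement in which $K$ does not appear.

\begin{theorem}[Non-uniform version]\label{main2}
Under the hypotheses of Theorem \ref{main}(b), $G$ has a finite index subgroup $(L,S_L)$ which is nilpotent of step at most $e^{35d}$, with $|S_L| \leq 5d$.
\end{theorem}

The deduction is a standard device, a variant of the compactness argument in \cite[Section 3]{st}.

\begin{proof}[Proof of Theorem \ref{main}(b) assuming Theorem \ref{main2}]
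First note that any finite index subgroup $(L,S_L)$ satisfies \eqref{qfi}, with $R=K$, for all large integers $K$. Indeed, $G = B(a) \cdot L$ for some integer $a$. Since $B(a+1)$ is finite, $B(a+1) \subset B(a) \cdot B_{S_L}(K)$ for all large $K$, and we multiply this on the left by $B(K-a)$.

Now let $\tilde G$ be the group with a generator $\tilde s$ for each $s \in S$, and a relation $\tilde s_1 \cdots \tilde s_l = \id$ whenever $l \leq 2R_0$ and $s_1 \cdots s_l = \id$ in $G$. The relations of length $2$ make its generating set $\tilde S$ symmetric. The natural surjection $\tilde G \to G$ is injective on $B_{\tilde S}(R_0)$, so $(\tilde G,\tilde S)$ is again an $(R_0,d)$-growth group. As $|S| \leq R_0^d$, only finitely many presentations arise in this way for given $R_0$ and $d$, up to renaming generators. By Theorem \ref{main2} and the previous paragraph, there is one $K = K(R_0,d)$ for which all of these groups are $(K,K,e^{35d},5d)$-virtually nilpotent. Every condition in Definition \ref{vn-def} passes from $(\tilde G,\tilde S)$ to its quotient $(G,S)$.
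\end{proof}

\section{Reduction to a key proposition}\label{reduct-sec}

The substance of the paper is the following statement, proved in Sections \ref{step1}--\ref{step4}.

\begin{proposition}[A finite-by-nilpotent subgroup]\label{key}
Under the hypotheses of Theorem \ref{main}(b), there exist
\begin{itemize}
\item a subgroup $(G',S')$ of index at most $R_0^{1/4}$, with $S' \subset B(2R_0^{1/4})$,
\item a normal subgroup $H$ of $G$, with $H \subset B(R_0)$, and
\item a positive integer $m \leq e^{35d}$,
\end{itemize}
such that $G'H/H$ is nilpotent of step at most $m-1$.
\end{proposition}

Any subgroup $L \leq G'$ that centralizes $H$ is then nilpotent of step at most $m$, because $L_m \subset H$ and so $L_{m+1} = [L_m,L]$ is trivial. It remains to find such a subgroup with finite index and few generators.

\begin{proof}[Proof of Theorem \ref{main2} assuming Proposition \ref{key}]
Let $\Gamma := G'H/H$. For each $1 \leq j \leq m-1$, choose elements of $(S')^{[j]}$ whose images form a basis of $(\Gamma_j/\Gamma_{j+1}) \otimes \Q$, and say that they have \emph{level} $j$. List all the chosen elements as $x_1,\ldots,x_r$, in non-decreasing order of level.

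The products $x_1^{a_1} \cdots x_r^{a_r}$ with integer exponents are distinct. For suppose that two of them agree, and that their exponents first differ at an element of level $j$. Cancelling the common initial factors and projecting to $\Gamma_j/\Gamma_{j+1}$ gives a non-trivial linear relation among the elements of level $j$, which is impossible.

An element of $(S')^{[j]}$ is a word of length $3 \cdot 2^{j-1}-2 \leq 2^m$ in $S'$. By \eqref{threshold} we have $m \leq \frac{1}{100}\log R_0$, so $|x_i| \leq 2^{m+1}R_0^{1/4} \leq R_0^{1/3}$. Suppose that $r \geq q := \lceil 2d \rceil$. Then the products $x_1^{a_1}\cdots x_q^{a_q}$ with $0 \leq a_i \leq R_0^{1/2}$ are more than $R_0^{q/2} \geq R_0^d$ distinct elements of $B(qR_0^{5/6}) \subset B(R_0)$, a contradiction. Hence $r < 2d$.

Let $t := |\Aut(H)|$, and let $L$ be generated by $S_L := \{\id, x_1^{\pm t},\ldots,x_r^{\pm t}\}$. Then $|S_L| \leq 5d$. Also $L$ centralizes $H$, so it is nilpotent of step at most $m$. If $\bar L$ is the image of $L$ in $\Gamma$, then $\bar L \cap \Gamma_j$ projects to a subgroup of full rank, and hence of finite index, in the finitely generated abelian group $\Gamma_j/\Gamma_{j+1}$. The index of $\bar L$ in $\Gamma$ is the product of these indices, so it is finite. Since $H$ and $|G:G'|$ are finite, $L$ has finite index in $G$.
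\end{proof}

\section{First step for Proposition \ref{key}: averaging over many scales}\label{step1}

From here through Section \ref{step4} we fix the parameters
$$ D := \lceil 10d \rceil, \quad k := 4^D, \quad m := Dk^2, \quad n := \lfloor \tfrac14 \log_2 R_0 \rfloor, \quad \rho := 2^n, $$
and write $N := |B(R_0)|$. One should think of $D,k,m$ as bounded, and of $\rho \approx R_0^{1/4}$ as large. Since $10 \leq D \leq 11d$, we have
$$ m \leq 11d \cdot 2^{44d} \leq e^{35d} \leq \tfrac{1}{100}\log R_0, $$
and so $n \geq 8m$. It follows that $\rho^4 \leq R_0 \leq \rho^5$ and $\rho \geq n^2 \geq nD$. In particular,
\begin{equation}\label{params}
\rho \geq 256^m, \qquad 2^\rho \geq \rho^D, \qquad N \leq \rho^{D/2}.
\end{equation}

Put $r_j := 2^j\rho^2$, let $\mu_j$ be the uniform probability measure on $B(r_j)$, and define
$$ \phi := \mu_0 * \mu_1 * \cdots * \mu_{n-1}. $$
This is a probability measure supported in $B(r_n) = B(\rho^3)$.

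Recall that the singular values $\sigma_1(T) \geq \sigma_2(T) \geq \cdots$ of a linear map $T$ between finite-dimensional Euclidean spaces are the square roots of the eigenvalues of $T^*T$, followed by zeros. The singular value decomposition shows that:
\begin{itemize}
\item $\sum_i \sigma_i(T)^2$ is the sum of the squared lengths of the images of an orthonormal basis;
\item $\sigma_1(T)\cdots\sigma_k(T) = \|\bigwedge^k T\|$ is the largest factor by which $T$ expands $k$-dimensional volume, and is therefore submultiplicative in $T$;
\item $T$ has norm at most $\sigma_k(T)$ on some subspace of codimension less than $k$.
\end{itemize}

\begin{lemma}[Bounded approximate rank]\label{rank}
There is a subspace $W_0 \subset \ell^2(B(\rho^2))$ of codimension less than $k$ such that $\|f*\phi\|_2 \leq \rho^{-D}\|f\|_2$ for all $f \in W_0$.
\end{lemma}

\begin{proof}
Define $T_j : \ell^2(B(r_j)) \to \ell^2(B(r_{j+1}))$ by $T_j f := f * \mu_j$. Using the basis of point masses, we compute
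$$ \sum_i \sigma_i(T_j)^2 = \sum_{y \in B(r_j)} \|\lambda_y \mu_j\|_2^2 = |B(r_j)| \cdot \frac{1}{|B(r_j)|} = 1. $$
By the inequality of the arithmetic and geometric means, $\sigma_1(T_j)\cdots\sigma_k(T_j) \leq k^{-k/2}$. The composition $T := T_{n-1}\cdots T_0$ is the map $f \mapsto f*\phi$ on $\ell^2(B(\rho^2))$, and
$$ \sigma_k(T)^k \leq \sigma_1(T)\cdots\sigma_k(T) \leq \prod_{j=0}^{n-1} \sigma_1(T_j)\cdots\sigma_k(T_j) \leq k^{-kn/2}. $$
Thus $\sigma_k(T) \leq k^{-n/2} = \rho^{-D}$.
\end{proof}

\section{Second step for Proposition \ref{key}: a subgroup with small generators}\label{step2}

Translations do not preserve $\ell^2(B(\rho^2))$, so we replace the sharp cutoff by an exponential weight. Let $\HH$ be the Hilbert space of functions on $G$ for which
$$ \|f\|_\HH := \Big( \sum_{x \in G} 4^{|x|/\rho} f(x)^2 \Big)^{1/2} $$
is finite. Write $U_g$ for left translation by $g$ regarded as an operator on $\HH$, keeping $\lambda_g$ for the isometry of $\ell^2(G)$. Define $A : \HH \to \ell^2(G)$ by $Af := f*\phi$. Since $\|f\|_2 \leq \|f\|_\HH$ and $|gx| \leq |g|+|x|$, we have
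\begin{equation}\label{basic}
\|A\| \leq 1, \qquad \lambda_g A = AU_g, \qquad \|U_g\| \leq 2^{|g|/\rho}.
\end{equation}

Let $W$ consist of those $f \in \HH$ whose restriction to $B(\rho^2)$ lies in $W_0$. This is a closed subspace of codimension less than $k$. The part of $f$ outside $B(\rho^2)$ has $\ell^2$ norm at most $2^{-\rho}\|f\|_\HH$. So Lemma \ref{rank} gives $\|Af\|_2 \leq (\rho^{-D}+2^{-\rho})\|f\|_\HH$ for $f \in W$. If $P$ is the orthogonal projection of $\HH$ onto $W^\perp$, then $P$ has rank less than $k$, and by \eqref{params}
\begin{equation}\label{AP}
\|A - AP\| \leq \eta, \qquad \hbox{where } \eta := 2\rho^{-D}.
\end{equation}

\begin{definition}[Small elements]
An element $g \in G$ is \emph{$(\alpha,\delta)$-small} if there is a bounded operator $V$ on $\HH$ with
$$ \|V - I\| \leq \alpha \qquad \hbox{and} \qquad \|\lambda_g A - AV\| \leq \delta. $$
\end{definition}

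Set $\eps := 17\rho^{-1/k^2}$. By \eqref{params}, $\eps \leq 17 \cdot 256^{-D} \leq 1/16$.

\begin{lemma}[Pigeonholing]\label{box}
There is a subgroup $(G',S')$ of $G$ of index at most $\rho$, with $S' \subset B(2\rho)$, such that every element of $S'$ is $(\eps,6\eta)$-small.
\end{lemma}

\begin{proof}
For $g \in B(\rho)$, put $M_g := PU_gP$. From \eqref{basic} we have $\|U_g\| \leq 2$ and
$$ \lambda_g A - AM_g = \lambda_g(A-AP) + (A-AP)U_gP. $$
Hence, by \eqref{AP},
\begin{equation}\label{model}
\|\lambda_g A - AM_g\| \leq 3\eta.
\end{equation}

The $M_g$ lie in the ball of radius $2$ in the normed space of operators $M$ with $M = PMP$, which has dimension at most $k^2$. Take a maximal $\eps/4$-separated subset of this ball. Comparing the volumes of balls of radii $\eps/8$ and $2+\eps/8$, we see that it has at most
$$ (1+16/\eps)^{k^2} \leq (17/\eps)^{k^2} = \rho $$
points. Colour each $g \in B(\rho)$ by one of these points within $\eps/4$ of $M_g$. Define
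$$ S' := \{ h^{-1}g : g,h \in B(\rho) \hbox{ have the same colour} \}, $$
a symmetric subset of $B(2\rho)$, and let $G'$ be the group it generates. Elements of the same colour lie in the same left coset of $G'$, so $B(\rho)$ meets at most $\rho$ cosets. Lemma \ref{orbit}, applied to $G/G'$, gives $|G:G'| \leq \rho$.

If $g$ and $h$ have the same colour, then $\|M_g-M_h\| \leq \eps/2$. So the operator $V := I + U_{h^{-1}}(M_g-M_h)$ satisfies $\|V-I\| \leq \eps$. Finally, by \eqref{basic},
$$ \lambda_{h^{-1}g}A - AV = \lambda_{h^{-1}}\big( (\lambda_g A - AM_g) - (\lambda_h A - AM_h) \big), $$
and this has norm at most $6\eta$ by \eqref{model}.
\end{proof}

\section{Third step for Proposition \ref{key}: shrinking commutators}\label{step3}

When we take a commutator, the first parameters of smallness multiply, while the second loses only a constant factor.

\begin{lemma}[Commutators of small elements]\label{comm}
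Let $g$ be $(\alpha,\delta)$-small and let $h$ be $(\beta,\delta)$-small, where $\alpha,\beta \leq 1/2$. Then $[g,h]$ is $(8\alpha\beta,24\delta)$-small.
\end{lemma}

\begin{proof}
Let $U$ and $V$ be operators witnessing the smallness of $g$ and $h$. They are invertible by the Neumann series, with $\|U^{\pm1}\|, \|V^{\pm1}\| \leq 2$. Put $Z := UV(VU)^{-1}$. Then
$$ Z - I = \big( (U-I)(V-I) - (V-I)(U-I) \big)(VU)^{-1} $$
has norm at most $8\alpha\beta$. Next,
$$ \lambda_{gh}A - AUV = \lambda_g(\lambda_h A - AV) + (\lambda_g A - AU)V $$
has norm at most $3\delta$, and by symmetry so does $\lambda_{hg}A - AVU$. Since $[g,h]hg = gh$, we have
$$ (\lambda_{[g,h]}A - AZ)VU = \lambda_{[g,h]}(AVU - \lambda_{hg}A) + (\lambda_{gh}A - AUV). $$
The right-hand side has norm at most $6\delta$, so $\|\lambda_{[g,h]}A - AZ\| \leq 24\delta$.
\end{proof}

Let $(G',S')$ be given by Lemma \ref{box}. As $8\eps \leq 1/2$, induction on $j$ shows that every element of $(S')^{[j]}$ is $((8\eps)^j, 24^j\eta)$-small. The choice $m = Dk^2$ gives $(8\eps)^m = 136^m\rho^{-D}$. Using $\|A\| \leq 1$, we conclude that each $c \in (S')^{[m]}$ obeys
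$$ \|\lambda_c A - A\| \leq (8\eps)^m + 24^m\eta \leq 2 \cdot 136^m \rho^{-D}. $$
Apply this to the point mass at $y \in B(\rho)$, which has norm at most $2$ in $\HH$ and is sent by $A$ to $\lambda_y\phi$. Since $4 \cdot 136^m \leq 256^m \leq \rho$, we obtain
\begin{equation}\label{fix}
\|\lambda_{y^{-1}cy}\phi - \phi\|_2 = \|\lambda_c\lambda_y\phi - \lambda_y\phi\|_2 \leq \rho^{1-D}
\end{equation}
for all $c \in (S')^{[m]}$ and $y \in B(\rho)$.

\section{Final step for Proposition \ref{key}: a finite normal subgroup}\label{step4}

We now use the growth hypothesis, through the bound $N \leq \rho^{D/2}$ in \eqref{params}. It gives $\rho^{1-D} < \rho^{-3D/4} \leq N^{-3/2}$.

\begin{lemma}[Almost fixing $\phi$ forces finiteness]\label{finite}
Let $X \subset G$ be a finite non-empty set such that $\|\lambda_x\phi - \phi\|_2 < N^{-3/2}$ for all $x \in X$. Then the group generated by $X$ is contained in $B(R_0)$.
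\end{lemma}

\begin{proof}
The hypothesis also holds for $x^{-1}$, so we may assume that $X$ is symmetric. The probability measure $\phi$ is supported on at most $N$ points, so $\|\phi\|_2 \geq N^{-1/2}$ by the Cauchy--Schwarz inequality. If $g$ is a product of at most $N$ elements of $X$, the triangle inequality gives
$$ \|\lambda_g\phi - \phi\|_2 < N^{-1/2} \leq \|\phi\|_2. $$
The supports of $\lambda_g\phi$ and $\phi$ must therefore meet, whence $g \in B(2\rho^3) \subset B(R_0)$. Thus $B_X(N) \subset B(R_0)$, and in particular $|B_X(N)| \leq N$. By Lemma \ref{orbit}, $B_X(N)$ is the whole group generated by $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For integers $0 \leq j \leq \rho$, let $H(j)$ be the group generated by the elements $y^{-1}cy$ with $c \in (S')^{[m]}$ and $y \in B(j)$. These groups increase with $j$. By \eqref{fix} and Lemma \ref{finite} they all lie in $B(R_0)$, and so have order at most $N < 2^\rho$. A strict inclusion of finite groups at least doubles the order, so $H(j) = H(j+1)$ for some $j < \rho$. Call this group $H$.

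For $s \in S$ we have $s^{-1}Hs \subset H(j+1) = H$, so $H$ is normal in $G$. It contains $(S')^{[m]}$, so $G'H/H$ is nilpotent of step at most $m-1$. The required bounds on $|G:G'|$ and $S'$ follow from Lemma \ref{box}, since $\rho \leq R_0^{1/4}$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Effectivization}

All the bounds in Proposition \ref{key} are explicit, so Theorem \ref{explicit} requires only a count of automorphisms.

\begin{proof}[Proof of Theorem \ref{explicit}]
Let $G'$, $H$ and $m$ be as in Proposition \ref{key}, and let $Z$ be the centralizer of $H$ in $G$, which is a normal subgroup. The group $H$ has order at most $R_0^d$ and can be generated by at most $\log_2|H|$ elements. Hence
$$ |G:Z| \leq |\Aut(H)| \leq |H|^{\log_2|H|} \leq \exp(\tfrac32 d^2\log^2 R_0). $$
As noted after Proposition \ref{key}, $G' \cap Z$ is nilpotent of step at most $m$. Its index is at most $R_0^{1/4}|G:Z| \leq \exp(2d^2\log^2R_0)$. For a normal subgroup, intersect $Z$ instead with the kernel of the action of $G$ on $G/G'$. The index is then at most $\lfloor R_0^{1/4} \rfloor! \cdot |G:Z| \leq e^{R_0}$.
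\end{proof}

\begin{remark}
The double exponential in \eqref{threshold} has a simple source. The rank in Lemma \ref{rank} is $k = e^{O(d)}$, and Lemma \ref{box} pigeonholes in a space of dimension up to $k^2$ using at most $R_0^{1/4}$ colours. The argument therefore needs $\log R_0$ to exceed a power of $k$.
\end{remark}

\end{document}
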